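\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cyc}{\langle\gamma\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{jthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Quadratic differentials with prescribed foliations]{Quadratic differentials with prescribed foliations\\ on punctured and infinite surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which pairs of measured laminations on an arbitrary hyperbolic surface arise from the horizontal and vertical foliations of a holomorphic quadratic differential, and show that the differential is unique. There is no hypothesis on the topology or the area, and leaves of infinite weight are allowed. We deduce that, in every genus, meromorphic quadratic differentials with poles of given orders are parametrized homeomorphically by the filling pairs of laminations. This replaces the transversality hypothesis in a theorem of Dias-Gupta-Trnkova by a necessary and sufficient condition, and takes the Gardiner-Masur theorem beyond the finite-area setting of Sagman-\v{S}ari\'c.
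\end{abstract}

\maketitle

\section{Introduction}

A non-zero holomorphic quadratic differential equips a Riemann surface with a singular-flat metric and two transverse measured foliations. On a closed surface, either foliation can be prescribed once the complex structure is fixed (Hubbard-Masur, \cite{HM}). If the complex structure is allowed to vary, both can be prescribed precisely when they \textit{fill}, and then they determine the differential (Gardiner-Masur, \cite{GM}). The subject of this article is the second theorem on open surfaces.

Foliations with poles of order at least two were studied by Gupta-Wolf in \cite{GW0,GW2}. The problem of prescribing both foliations was solved on the plane by Au-Wan \cite{AW}. On a punctured surface of negative Euler characteristic, Dias-Gupta-Trnkova \cite[Theorem 1.2]{DGT} showed that a \textit{compatible} pair of foliations is induced by a unique meromorphic differential. Compatibility includes the hypothesis that the two foliations are transverse, and it remains to decide which pairs of equivalence classes can be put in that position. Moreover, the correspondence is shown there to be a homeomorphism only for the sphere with at most two poles. We settle both points, by first solving the realization problem on an arbitrary surface.

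\subsection*{Arbitrary surfaces}
Let $X=\HH/\Gamma$ be a complete oriented hyperbolic surface. We represent an equivalence class of foliations by a measured geodesic lamination. For differentials of finite area, the following is known:

\begin{jthm}[Sagman-\v{S}ari\'c, \cite{SS}]
Let $\mu,\nu$ be measured laminations on $X$ that are homotopic to partial measured foliations with finite Dirichlet integral. Every complete simple geodesic crosses $\mu$ or $\nu$ if and only if the pair is induced by an integrable holomorphic quadratic differential on a surface $Y$, through a homeomorphism $X\to Y$ whose lift extends to a homeomorphism of the ideal boundaries. This realization is unique.
\end{jthm}

We impose no integrability condition. We also allow infinite mass at the edge of a lamination (Definition \ref{lam}), since half-planes and infinite cylinders produce it. A \textit{realization} of $(\mu,\nu)$ is a quadratic differential on a surface homeomorphic to $X$ whose trajectories straighten to $\mu$ and $\nu$ with their crossings preserved (Definition \ref{real}). A geodesic of $\HH$ \textit{splits} the pair if it crosses no leaf, and each of its two closed sides contains a set of leaves of positive $(\mu+\nu)$-measure. The pair \textit{binds} if $\mu+\nu\neq0$ and no geodesic splits it.

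\begin{thm}\label{thm1}
Let $\mu,\nu$ be measured laminations on a complete oriented hyperbolic surface of any topological type. Then $(\mu,\nu)$ has a realization if and only if it binds, and the realization is unique up to isomorphism.
\end{thm}

\noindent\textit{Remark.} It is enough to test simple geodesics (Lemma \ref{bind}), so the filling pairs of \cite{SS} bind. Binding is strictly weaker: on the surface $\HH$, two crossing weighted geodesics bind, and are realized by a rectangle. The extension to the ideal boundary in \cite{SS} is an additional conclusion that we do not recover. It fails in our generality, where $X$ may be $\HH$ while $Y$ is $\C$.

\medskip

The differential is constructed in \S4 on a subset of the product of the two dual trees. This subset is an open version of the core of Guirardel \cite{Gui}, and is defined by linking at infinity, as in the work of Frankel \cite{Fra} and Frankel-Landry \cite{FL}. Binding is equivalent to a connectedness condition that appears, together with other conditions, in the work of Barthelm\'e-Bonatti-Mann \cite{BBM} on foliations of the plane without measures. Collapsing the complementary regions of two laminations is a classical device (see \cite{CB}). It is used in \cite{SS}, where uniqueness is also proved by embedding in a product of trees. The additional difficulty here is that the complementary regions need not be compact. The construction then takes place on an open subset of $X$, which has to be stretched over $X$ without changing the endpoints of the leaves.

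\subsection*{Punctured surfaces}
Fix a genus $g\geq0$ and a tuple $\nn=(n_1,\ldots,n_k)$, with $k\geq1$ and $n_i\geq2$, such that
\[
\chi:=6g-6+\sum_{i=1}^k(n_i+1)\geq1 .
\]
This omits only a few cases on the sphere, in which every differential is a monomial. Let $Q_g^\pm(\nn)$ be the space of marked differentials with a pole of order $n_i$ at the $i$-th point if $n_i>2$, and a pole of order \textit{at most} two, with a choice of sign for its residue, if $n_i=2$. Their foliations lie in spaces $\ML^h_g(\nn)$ and $\ML^v_g(\nn)$ of signed laminations, each homeomorphic to $\R^\chi$ (see \S2.4 and \S3). A pair of such laminations \textit{fills} if they are not both empty, and every non-zero compactly supported measured lamination crosses one of them.

\begin{thm}\label{thm2}
The map
\[
\Phi:Q^\pm_g(\nn)\to\ML_g^h(\nn)\times\ML_g^v(\nn),\qquad q\mapsto(\mathcal H(q),\mathcal V(q)),
\]
given by the horizontal and vertical foliations, is a homeomorphism onto the set of filling pairs. This set is open.
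\end{thm}

Unlike \cite{DGT}, we neither frame the double poles nor prescribe an asymptotic direction there. The residue is read off from the two signed transverse measures, and it may vanish. Thus simple poles and marked regular points belong to the same parametrization.

If $g=0$ and $\nn=(n)$ or $(2,n)$, every pair fills. The first case is the theorem of Au-Wan. If $g=0$ and $\nn=(n,m)$ with $n,m>2$, the only lamination to test is the core curve, and we obtain the condition in \cite[Theorem 1.1]{DGT}. Theorem \ref{thm2} is deduced from Theorem \ref{thm1} in \S5.

\section{Preliminaries}

\subsection{Measured laminations and their trees}
Throughout, $S^1=\partial\HH$, and laminations on $X$ are identified with their lifts to $\HH$.

\begin{defn}[Measured laminations]\label{lam}
Let $\mu$ be a $\Gamma$-invariant Borel measure on the space of geodesics of $\HH$, whose support consists of pairwise disjoint geodesics, called \textit{leaves}. A \textit{gap} is the closure of a component of the complement of the leaves. We call $\mu$ a \textit{measured lamination} if
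\begin{itemize}
\item each leaf has a neighborhood of finite measure, unless it bounds a gap that is a half-plane, and
\item each atom $\eta$ has a neighborhood $W$ with $\mu(W\setminus\{\eta\})<\infty$.
\end{itemize}
We exclude the measure consisting of a single geodesic of $\HH$ with infinite weight.
\end{defn}

Every measured lamination in the usual, locally finite, sense is included.

For $\mu\neq0$, the dual tree $T_\mu$ is formed as usual (see \cite{MS}). It has a point for each gap, and for each non-atomic leaf that bounds no gap. Each atom contributes an interval whose length is its weight, with ends identified with the adjacent gaps when these exist. We \textit{delete} the points given by half-plane gaps. Distance is the mass of the separating leaves, which is finite by Definition \ref{lam}.

Thus $s\in T_\mu$ determines a leaf or gap $P_s$, which is the convex hull of a closed set $A_s\subset S^1$. We call $s$ \textit{ordinary}, or an \textit{ordinary leaf}, if $P_s$ is a geodesic. A \textit{direction} at $s$ is a component of $T_\mu\setminus\{s\}$. The construction has the following properties.
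\begin{itemize}
\item[(T1)] $T_\mu$ is an $\R$-tree, it is a countable union of segments, and every point is interior to a segment. All but countably many points are ordinary, and $s\mapsto P_s$ takes the length measure to $\mu$.
\item[(T2)] The directions at $s$ correspond bijectively to the components of $S^1\setminus A_s$, and we identify the two. If $s'$ lies in the direction $I$ at $s$, then $A_{s'}\subset\overline I$, and every direction at $s'$ not containing $s$ is contained in $I$.
\item[(T3)] If ordinary points $s'$ tend to $s$ along a segment in the direction $I$, then the direction at $s'$ not containing $s$ increases to $I$.
\end{itemize}
For (T3), note that the geodesic spanning $I$ is either an atom or a limit of leaves from the side of $I$. For a second lamination $\nu$ and $t\in T_\nu$, we write $P_t$ for the leaf or gap and $B_t$ for its ideal boundary.

\subsection{Quadratic differentials and realizations}
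Let $q\neq0$ be a holomorphic quadratic differential on a simply connected surface. All but countably many trajectories are \textit{regular}, that is, they do not run into a zero. A regular horizontal trajectory is a properly embedded line, and it meets any embedded vertical arc at most once (see \cite[\S\S14--15]{Str}). The transverse measure is therefore a non-atomic measure on the set of regular horizontal trajectories. The same holds with the two foliations exchanged.

\begin{defn}[Realizations]\label{real}
A \textit{realization} of $(\mu,\nu)$ consists of a Riemann surface $Y$, a holomorphic quadratic differential $q\neq0$ on it, and an orientation-preserving homeomorphism $f:Y\to X$, with the following property. Identify the universal cover $\widetilde Y$ with $\HH$ using $f$. Then there are full-measure families of regular horizontal and vertical trajectories of $\widetilde Y$, called \textit{typical}, such that:
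\begin{itemize}
\item[(R1)] each has two distinct endpoints on $S^1$, and replacing it by the geodesic with those endpoints takes the two transverse measures to $\mu$ and $\nu$;
\item[(R2)] a horizontal one and a vertical one that meet have no common endpoint.
\end{itemize}
Two realizations are \textit{isomorphic} if there is a $\Gamma$-equivariant biholomorphism of their universal covers that preserves the differentials and the endpoints of almost every trajectory.
\end{defn}

\noindent\textit{Remark.} Condition (R2) says that straightening does not undo a crossing. It is automatic if no leaf of $\mu$ shares an endpoint with a leaf of $\nu$, but it cannot be dropped in general. Indeed, let $Y\subset\C$ be the region between the graphs of two increasing homeomorphisms of $[0,1]$ that agree only at $0$ and $1$. Let $q=dz^2$, and let $f:Y\to\HH$ shrink each graph to an ideal point. All these regions satisfy (R1), with $\mu=\nu$ a single atom of weight one.

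\subsection{Binding pairs}
The \textit{crossing graph} of $(\mu,\nu)$ has a vertex for each ordinary point of $T_\mu\sqcup T_\nu$, and an edge whenever the corresponding geodesics cross.

\begin{lem}\label{bind}
If $\mu+\nu\neq0$, the following are equivalent:
\begin{itemize}
\item[(a)] the pair binds;
\item[(b)] no lift of a simple geodesic of $X$ splits the pair;
\item[(c)] the crossing graph is connected.
\end{itemize}
In that case $\mu$ and $\nu$ are both non-zero.
\end{lem}

\begin{proof}
Ordinary leaves are dense in each support, and a closed half-plane contains positive mass exactly when it contains an ordinary leaf. A splitting geodesic is therefore either an isolated vertex of the graph or separates its vertices. So (c) implies (a), and clearly (a) implies (b).

Assume (b). There is no isolated vertex, since it would split the pair. In particular $\mu,\nu\neq0$. The leaves in a component $\mathcal C$ of the graph have a path-connected union, which is disjoint from the union for any other component. Hence no two endpoints of leaves of $\mathcal C$ separate two endpoints belonging to another component. If $K$ is the closed convex hull of $\mathcal C$, it follows that a boundary geodesic of $K$ crosses no leaf and none of its own translates. It also follows that a leaf of another component misses the interior of $K$. If such a leaf existed, the boundary geodesic of $K$ facing it would split the pair. This proves (c).
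\end{proof}

\subsection{Spaces of differentials and laminations}
Let $g,\nn$ be as in \S1. Start with a closed oriented surface of genus $g$ with $k$ labelled points. Delete those with $n_i=2$, and call them \textit{punctures}. Blow up each of the others to a boundary circle with $2(n_i-2)$ marked points, alternately \textit{horizontal} and \textit{vertical}. Call the result $S$.

\begin{defn}[Signed differentials]
A point of $Q_g^\pm(\nn)$ is an isomorphism class of the following data:
\begin{itemize}
\item a closed Riemann surface with $k$ labelled points, and a differential $q\neq0$ that is holomorphic elsewhere, with a pole of order $n_i$ if $n_i>2$ and of order at most two if $n_i=2$;
\item a \textit{marking}, namely an identification of the punctured and blown-up surface with $S$ that respects orientations and labels and takes the horizontal and vertical asymptotic directions to the corresponding marked points, up to isotopy fixing these points;
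\item at each puncture $p$, a number $a_p\in\C$ with $q=\big((a_p/2\pi i)^2z^{-2}+O(z^{-1})\big)dz^2$.
\end{itemize}
\end{defn}

This space is a manifold of real dimension $2\chi$. Indeed, if $2g-2+k>0$, the differentials with poles of order at most $n_i$ form a vector bundle of rank $3g-3+\sum n_i$ over Teichm\"uller space. By Riemann-Roch, the $k$ leading coefficients are independent linear functions on each fiber. We remove the zero section, take square roots of the leading coefficients at the punctures, require the others to be non-zero, and pass to the cover that records the marking along $\partial S$. If $g=0$ and $k\leq2$, normalize $q=P(z)z^{-n}dz^2$ so that $P$ is monic, with a chosen asymptotic direction at a higher-order pole at $\infty$ being the positive real one. (For $k=1$ take $n=0$ and $P$ centered.) The same description then applies to the coefficients of $P$.

Fix a complete hyperbolic structure $X_0$ on the interior of $S$, with cusps at the punctures and ideal boundary $\partial S$.

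\begin{defn}[Signed laminations]
A point $\lambda\in\ML^h_g(\nn)$ is a measured lamination on $X_0$ consisting of a compactly supported part and finitely many weighted arcs, which end at punctures or at horizontal marked points. The boundary-parallel arcs that cut off a single vertical marked point are all present, with infinite weight, and all other weights are finite. A sign is chosen at each puncture where some arc ends. We write $w_p(\lambda)\in\R$ for the signed total weight of the ends at $p$. The space $\ML^v_g(\nn)$ is defined by exchanging the two kinds of marked points.
\end{defn}

The horizontal foliation of $q\in Q_g^\pm(\nn)$ decomposes into finitely many half-planes, strips, ring domains and minimal domains \cite[\S11]{Str}. Discard the closed trajectories that encircle a puncture, and straighten the others (see \cite{Lev}). This gives $\mathcal H(q)\in\ML^h_g(\nn)$, in which the half-planes have become the arcs of infinite weight. We define $\mathcal V(q)$ in the same way, and choose the signs so that
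\begin{equation}\label{res}
a_p=w_p(\mathcal V(q))+i\,w_p(\mathcal H(q)).
\end{equation}

\section{The work of Thurston and Fock-Goncharov}

We recall the coordinates that give $\ML^h_g(\nn)$ its topology. The discussion for $\ML^v_g(\nn)$ is identical. Related signed spaces appear in \cite{GG}.

Choose an ideal triangulation of $S$ whose vertices are the punctures and the vertical marked points. It has $\chi$ interior edges. Foliate each triangle by three bands of infinite width, one around each corner, so that its leaf-space is a tripod with infinite legs. Given $x\in\R^\chi$, glue the triangles so as to preserve the transverse measure, with the two centers displaced by $x_e$ along the edge $e$. Discard the closed leaves around punctures, straighten the others, and use the direction of spiralling as the sign at each puncture.

\begin{thm}[Shear coordinates; {\cite[\S9]{Thu}, \cite[\S3]{FG}}]\label{shear}
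This construction is a bijection $\R^\chi\to\ML_g^h(\nn)$. With a suitable sign convention, $w_p$ is the sum of the $x_e$ over the ends of edges at $p$.
\end{thm}

The inverse is described in \cite{FG} for rational weights, and is the same for real ones. One spirals the arcs at each puncture according to the sign, and adds an infinite band of closed leaves at each puncture where no arc ends. Each triangle is then crossed by three infinite bands, from which one reads off the displacements.

We declare this bijection to be a homeomorphism, and shall need a test for convergence. The \textit{spectrum} $\sigma(\lambda)$ is the countable family consisting of
\begin{itemize}
\item the numbers $w_p(\lambda)$,
\item the intersection numbers $i(\lambda,\gamma)$ for $\gamma\in\pi_1(S)$, and
\item for any four distinct lifted vertical marked points $u_1,\ldots,u_4$ in cyclic order, the mass of the leaves that separate $u_1,u_2$ from $u_3,u_4$.
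\end{itemize}

\begin{lem}\label{spec}
If $\sigma(\lambda_j)\to\sigma(\lambda)$ term by term, then $\lambda_j\to\lambda$.
\end{lem}

\begin{proof}
In the universal cover the tripods glue to a tree, with metric $d$, in which $\gamma$ has translation length $i(\lambda,\gamma)$. For any point $y$, this length is
\begin{equation}\label{len}
\max\{0,\ d(y,\gamma^2y)-d(y,\gamma y)\}.
\end{equation}
If $y_i$ lies on the ray dual to the infinite-weight arc around $u_i$, then the mass in the third item is
\begin{equation}\label{cr}
\tfrac12\big(d(y_1,y_3)+d(y_2,y_4)-d(y_1,y_2)-d(y_3,y_4)\big).
\end{equation}
Each expression involves only finitely many tripods, so $\sigma$ is continuous on $\R^\chi$. It is also positively homogeneous.

Next, $\sigma$ is injective. If $\partial S\neq\emptyset$, the lifted vertical marked points are not endpoints of leaves, and they separate any two possible endpoints. Hence the masses \eqref{cr} determine the measure. If $\partial S=\emptyset$, let $\gamma,\delta$ have disjoint axes that project to non-simple closed geodesics. The mass separating these axes is the distance between the characteristic sets of $\gamma$ and $\delta$ in the tree. By \cite[\S1]{CM}, this distance is
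\[
\tfrac12\max\{0,\ i(\lambda,\gamma\delta)-i(\lambda,\gamma)-i(\lambda,\delta)\}.
\]
Such axes are dense among all geodesics, so again the measure is determined. The $w_p$ determine the signs.

Now suppose that $\sigma(x_j)\to\sigma(x)$. If $|x_j|\to\infty$ along a subsequence, a limit of $x_j/|x_j|$ would have the same spectrum as $0$. So $(x_j)$ is bounded, and $x$ is its only limit point.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We may assume that $\mu,\nu\neq0$. In \S4.1 we associate a flat surface $\LL$ to the pair, and in \S4.2 we show that it is the only candidate for the universal cover of a realization. In \S\S4.3--4.4 we construct the homeomorphism $\LL/\Gamma\to X$ when the pair binds.

\subsection{The linked set}
Two disjoint closed subsets of $S^1$ are \textit{linked} if two points of one separate two points of the other. Equivalently, their convex hulls meet. Define
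\[
\LL=\{(s,t)\in T_\mu\times T_\nu \mid A_s\text{ and }B_t\text{ are disjoint and linked}\}.
\]
For ordinary $s$ and $t$, the condition says that $P_s$ and $P_t$ cross.

Let $(s,t)\in\LL$. By compactness, only finitely many directions $I_1,\ldots,I_m$ at $s$ meet $B_t$, and equally many directions $J_1,\ldots,J_m$ at $t$ meet $A_s$. Here $m\geq2$. We index them modulo $m$, so that $I_1,J_1,\ldots,I_m,J_m$ cover $S^1$ in anticlockwise order.

Choose an ordinary point $s_i$ in the direction $I_i$, and let $I_i'\subset I_i$ be the direction at $s_i$ not containing $s$. Choose $t_j$ and $J'_j\subset J_j$ likewise. By (T3), we can do this so that the arcs $I'_i,J'_j$ still cover $S^1$. Let $N$ be the component of $T_\mu\setminus\{s_1,\ldots,s_m\}$ containing $s$, and define $N'\subset T_\nu$ similarly.

\begin{lem}\label{star}
For $(s',t')\in N\times N'$, the sets $A_{s'}$ and $B_{t'}$ are disjoint. Moreover,
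\[
\LL\cap(N\times N')=\bigcup_{j=1}^m\ \bigcup_{i\in\{j,j+1\}}[s,s_i)\times[t,t_j).
\]
\end{lem}

\begin{proof}
The complement of $\bigcup I'_i$ consists of $m$ closed arcs $\alpha_j\subset J'_j$, and that of $\bigcup J'_j$ consists of $m$ closed arcs $\beta_i\subset I_i'$. These arcs, which may be points, are disjoint and occur in the order $\beta_1,\alpha_1,\ldots,\beta_m,\alpha_m$.

For $s'\in N$, (T2) shows that $I'_i$ lies in the direction at $s'$ containing $s_i$. Hence $A_{s'}\subset\bigcup\alpha_j$. Further, $A_{s'}$ meets every $\alpha_j$ if $s'=s$, exactly $\alpha_{i-1}$ and $\alpha_i$ if $s'\in(s,s_i)$, and only one $\alpha_j$ otherwise. In the same way, $B_{t'}\subset\bigcup\beta_i$ meets every $\beta_i$ if $t'=t$, exactly $\beta_j$ and $\beta_{j+1}$ if $t'\in(t,t_j)$, and only one $\beta_i$ otherwise. Both assertions follow.
\end{proof}

We call this neighborhood of $(s,t)$ a \textit{star}. It is a cycle of $2m$ Euclidean rectangles. Stars form a basis of the topology of $\LL$, so $\LL$ is a singular-flat surface, possibly empty or disconnected, with cone angle $m\pi$ at $(s,t)$. Orient each star by the order $I_1,J_1,\ldots,I_m,J_m$. These orientations agree on overlaps, as they all come from the orientation of $S^1$.

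Let $x$ and $y$ denote arclength in $T_\nu$ and $T_\mu$ respectively. The oriented charts $z=x+iy$ differ by half-translations. They define a $\Gamma$-invariant complex structure and holomorphic quadratic differential on $\LL$, for which $s$ is constant along horizontal arcs.

\begin{lem}\label{leaf}
For ordinary $s$, the set $\LL_s=\LL\cap(\{s\}\times T_\nu)$ is empty or is a single regular horizontal trajectory. The analogous statement holds for ordinary $t$. The pair binds if and only if $\LL$ is connected and projects onto both trees.
\end{lem}

\begin{proof}
Since $A_s$ has two points, $m=2$ along $\LL_s$. So $\LL_s$ is a union of regular trajectories. Let $(s,t_1),(s,t_2)\in\LL$ and $t\in(t_1,t_2)$. One point of $A_s$ lies in a direction at $t_1$ not containing $t$, and hence in the direction at $t$ containing $t_1$. The same holds for $t_2$. So the two points of $A_s$ lie in different directions at $t$, which means that $(s,t)\in\LL$. Thus $\LL_s$ is connected.

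Points with both coordinates ordinary are dense in $\LL$, and they are the edges of the crossing graph. If the graph is connected, it follows that $\LL$ is connected. Its projections are then connected and contain all ordinary points, so they are onto by (T1). Conversely, the ordinary leaves whose trajectories meet a given star lie in one component of the graph. So the graph is connected if $\LL$ is connected and projects onto both trees. Now apply Lemma \ref{bind}.
\end{proof}

\subsection{Necessity and uniqueness}

\begin{prop}\label{unique}
For any realization of $(\mu,\nu)$, there is an equivariant biholomorphism $\Pi:\widetilde Y\to\LL$ preserving the differentials. It takes almost every horizontal trajectory to some $\LL_s$ such that $A_s$ is its pair of endpoints, and likewise for vertical trajectories. Moreover, the pair binds.
\end{prop}

\begin{proof}
We first assign an ordinary point $s(h)$ to almost every horizontal trajectory $h$, such that $A_{s(h)}$ is its pair of endpoints. There is no choice unless $h$ straightens to an atom. The trajectories that straighten to a given atom are linearly ordered from one side of it to the other, and their order and measure give a map to its interval in $T_\mu$. For an atom of infinite weight we measure from the side containing the other leaves. This is possible because the trajectories separating two given ones have finite measure. We restrict the word typical to those $h$ for which $s(h)$ is defined.

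By (R1), the map $h\mapsto s(h)$ takes the transverse measure to the length measure. Disjoint lines in $\HH$ are arranged as their endpoints are, so $d(s(h),s(h'))$ is the measure of the trajectories separating $h$ from $h'$. Hence the map extends continuously to $\widetilde Y\to T_\mu$. The extension is constant on horizontal arcs, and isometric on embedded vertical arcs, including those through a zero. Together with the vertical counterpart $v\mapsto t(v)$, this defines an equivariant map $\Pi:\widetilde Y\to T_\mu\times T_\nu$.

\smallskip
\textit{$\Pi$ is a local isomorphism to $\LL$.} Let $y$ have cone angle $m\pi$, and let $\Pi(y)=(s,t)$. Surround $y$ by a small polygon with sides on typical trajectories $h_1,v_1,\ldots,h_m,v_m$. Let $I'_i$ and $J'_j$ be the open arcs cut off by $h_i$ and $v_j$ on the side away from $y$. By (R2), each of these arcs has one endpoint in the preceding arc and the other in the following one. So they cover $S^1$.

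The points $s(h_i)$ lie in distinct directions at $s$. By (T2), the $I_i'$ therefore lie in distinct components of $S^1\setminus A_s$. Likewise, the $J'_j$ lie in distinct components of $S^1\setminus B_t$. Hence $A_s\cap B_t=\emptyset$, each $I'_i$ meets $B_t$, and each $J'_j$ meets $A_s$. Thus $(s,t)\in\LL$, and $\Pi$ maps the open polygon, rectangle by rectangle, onto the star defined by the $s(h_i)$ and $t(v_j)$. It preserves orientation because $f$ does.

\smallskip
\textit{$\Pi$ is injective.} Otherwise two disjoint open rectangles have the same image. For almost every $s$, the horizontal trajectories through them at position $s$ coincide, since otherwise the length measure would be counted twice. The same holds for vertical trajectories. We obtain a horizontal and a vertical trajectory that meet twice, which is impossible.

\smallskip
\textit{$\Pi$ is surjective.} Almost every point of either tree comes from a typical trajectory, and two trajectories with linked endpoints meet. So any point of $\LL$ has a small star whose boundary is the image of a closed polygon in $\widetilde Y$. That polygon bounds a disk. If the image of the disk were not the closed star, the two together would form a sphere with a non-zero holomorphic quadratic differential. Hence the star is in the image.

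\smallskip
Finally, $\LL$ is connected because $\widetilde Y$ is. Its projections are connected sets of full measure, so they are onto by (T1). The pair binds by Lemma \ref{leaf}.
\end{proof}

\subsection{An open subsurface of $X$}
For the rest of \S4, assume that the pair binds. We use the following form of Moore's theorem (see \cite[Theorem A]{Sie} and \cite[\S25]{Dav}). The cell-like sets that occur below are points, arcs and closed disks.

\begin{thm}\label{moore}
A proper surjection between surfaces with cell-like point-preimages can be approximated by homeomorphisms properly homotopic to it, within any prescribed positive continuous error function.
\end{thm}

A common leaf of $\mu$ and $\nu$ crosses no leaf. Since it does not split the pair, it is not an atom, and it bounds a half-plane gap of both laminations. Remove these closed half-planes from $\HH$. They are disjoint, hence locally finite, so what remains is an open convex set $D$. It contains all the ordinary leaves, and the laminations are transverse in it. Thus $D$ has rectangular topological charts in which the leaves of $\mu$ are horizontal and those of $\nu$ are vertical.

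Replace each atom of weight $w\leq\infty$ by its product with $[0,w]$. In a chart, this replaces countably many points of each factor by closed intervals, so the result $\widehat D$ is a surface. Apply Theorem \ref{moore} to the collapsing map $\widehat D/\Gamma\to D/\Gamma$. This identifies $\widehat D$ equivariantly with $D$, in such a way that collapsing moves points a distance at most one.

Each point of $\widehat D$ has a $\mu$-coordinate, which is a point of $T_\mu$ or a half-plane gap, and similarly a $\nu$-coordinate. For ordinary $s$, the points with $\mu$-coordinate $s$ form a proper line $\ell_s$ in $\HH$ with endpoints $A_s$. We define $\ell_t$ likewise. Let $\Omega$ be the set of points whose pair of coordinates lies in $\LL$, and let $\kappa:\Omega\to\LL$ be the resulting map. Lines of the same family are disjoint, and $\ell_s$ can meet $\ell_t$ only in $\Omega$.

\begin{lem}\label{omega}
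The set $\Omega$ is open, connected and simply connected. The map $\kappa$ is a proper surjection of degree one with cell-like point-preimages. The action of $\Gamma$ on $\LL$ is free and properly discontinuous.
\end{lem}

\begin{proof}
Consider a star, with the notation of Lemma \ref{star}. The closed inner sides of the geodesics $P_{s_i}$ and $P_{t_j}$ intersect in a compact set, because the $I'_i,J'_j$ cover $S^1$. A half-plane gap of $\mu$ on the inner side of every $s_i$ has its ideal boundary in some $\alpha_j\subset J_j'$, so it misses this compact set. The same holds for $\nu$.

Hence the lines $\ell_{s_i},\ell_{t_j}$ bound a compact polygon in $\widehat D$, whose interior points have coordinates $(s',t')\in N\times N'$. For such a point $P_{s'}$ meets $P_{t'}$, so $(s',t')\in\LL$ by Lemma \ref{star}. The interior of the polygon is therefore the preimage of the star, and its sides are in the same cyclic order as those of the star. This shows that $\Omega$ is open, and that $\kappa$ is continuous, proper and of degree one.

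The preimage of $(s,t)$ is homeomorphic to $P_s\cap P_t$, which is non-empty, compact and convex. Since $\LL$ is connected, so is $\Omega$. Properness of $\kappa$ shows that $\Gamma$ acts properly discontinuously on $\LL$. The action is free because $\Gamma$ is torsion-free.

A point of $\widehat D\setminus\Omega$ either has a half-plane gap as a coordinate, or has coordinates $(s,t)$ with $A_s\cap B_t\neq\emptyset$. The points with that coordinate, or that pair of coordinates, form a closed connected non-compact subset of $\widehat D\setminus\Omega$. Thus the complement of $\Omega$ in the plane $\widehat D$ has no compact component, and $\Omega$ is simply connected.
\end{proof}

Put $Y=\LL/\Gamma$ and $U=\Omega/\Gamma$. The inclusion $U\subset X$ is a homotopy equivalence. The next lemma will let us enlarge $U$ while keeping a closed set fixed.

\begin{lem}\label{engulf}
Let $U\subset X$ be open, with the inclusion a homotopy equivalence. Let $R\subset U$ be non-empty, connected and closed in $X$, and suppose that every component of its preimage in $\HH$ is unbounded. Then any compact $K\subset X$ can be moved into $U$ by a compactly supported isotopy of $X$ that fixes $R$.
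\end{lem}

\begin{proof}
Triangulate $X$ so finely that the closed simplices meeting $R$ form a subcomplex $A\subset U$. We may take $K$ to be a finite connected subcomplex meeting $A$. We move its simplices into $U$ one at a time, keeping $A$ fixed, and add each to $A$ so that $A$ stays connected. An edge with only one end in $A$ can be shrunk towards $A$. A triangle with boundary in $A$ already lies in $U$, because its boundary is null-homotopic in $U$.

Let $e$ be an edge with both ends in $A$, and let $W$ be the component of $X\setminus A$ containing its interior. Write $\widetilde A$ and $\widetilde U$ for the full preimages in $\HH$. A component $\widetilde W$ of the preimage of $W$ is simply connected, since $\widetilde A$ has no compact component. Also $\widetilde U$ is connected, so the Mayer-Vietoris sequence of $\HH=\widetilde U\cup(\HH\setminus\widetilde A)$ shows that $\widetilde U\cap\widetilde W$ is connected.

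Remove from $W$ a thin open regular neighborhood of $A$ with closure in $U$, and call the resulting bordered surface $W'$. By the previous paragraph, the arc $e\cap W'$ is homotopic in $W'$, relative to its ends, to a path in $U$. Let $M\subset U$ be a compact regular neighborhood of that path in $W'$. By removing bigons, we can isotope the arc off the frontier of $M$ relative to $\partial W'$. It then lies in $M$.
\end{proof}

\subsection{Constructing the marking}

\begin{prop}\label{mark}
There is an equivariant orientation-preserving homeomorphism $\tilde f:\LL\to\HH$ such that $\tilde f(\LL_s)$ has endpoints $A_s$ for every ordinary $s$, and likewise for every ordinary $t$.
\end{prop}

\begin{proof}
Choose a countable invariant set of ordinary leaves that is dense in every segment of both trees. Represent each end of each chosen line by a ray $\rho$ that starts in $\Omega$, and let $\xi\in S^1$ be its endpoint. By Lemma \ref{leaf}, $\rho^\circ=\rho\cap\Omega$ is an initial interval of $\rho$, which $\kappa$ maps homeomorphically onto a ray of a trajectory. The \textit{tail} $\rho\setminus\rho^\circ$ may be empty, and it is disjoint from all the other rays. In Steps 1--4 we arrange that $\tilde f\kappa(\rho^\circ)$ converges to $\xi$ for each of these rays.

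\smallskip
\textit{Step 1: Rays that impose no condition.} If the line of $\rho$ is invariant under a non-trivial element of $\Gamma$, then any equivariant $\tilde f$ will do.

Suppose that the limit set of $\Gamma$ accumulates at $\xi$ from both sides. Then $\xi$ has arbitrarily small half-plane neighborhoods bounded by axes of elements $\gamma\in\Gamma$. For such a $\gamma$, a core curve of the annulus $\Omega/\cyc$ is also a core curve of $\HH/\cyc$, and it misses the tail. So $\rho^\circ$ exits $\Omega/\cyc$ on the side facing $\xi$. The two sides are distinguished by the orientation. Hence, for any equivariant orientation-preserving $\tilde f$, the ray $\tilde f\kappa(\rho^\circ)$ eventually stays in the given half-plane. It therefore converges to $\xi$.

\smallskip
\textit{Step 2: Making the other rays proper.} The remaining rays project to embedded rays $\rho_1,\rho_2,\ldots$ in $X$, one for each orbit. For each of them, $\xi$ is in the closure of a complementary interval of the limit set. The geodesic spanning such an interval, when its ends are distinct, projects to a closed geodesic or to a proper line. So $\rho_i$ is proper, unless its leaf spirals onto a closed geodesic $c$.

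In the latter case, the translates of the leaf along the corresponding lift of $c$ are equally spaced in the dual tree, so infinite mass accumulates at $c$. By Definition \ref{lam}, $c$ is not an atom, and it bounds a funnel whose lifts are half-plane gaps. Let $F$ be the preimage of this closed funnel in $\widehat D/\Gamma$, or the funnel itself if it was removed in forming $D$. We obtain a disjoint, locally finite family $F_1,F_2,\ldots$ of half-open annuli, closed in $X$ and missing $U$.

A line that enters a lift of $F_j$ stays in it. Sending the point of entry to the endpoint is continuous and weakly monotone on the closed set of entry points of all the blown-up leaves. It therefore extends to a continuous, weakly monotone, equivariant map from the lifted curve $\partial F_j$ to the lifted ideal boundary of $F_j$. (If no line enters, take any such map.) This map is the limit of an equivariant isotopy of homeomorphisms. So we can stretch a thin collar of $\partial F_j$ in $X\setminus F_j$ over its union with $F_j$, by a homeomorphism with this boundary extension.

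Do this for all $j$, and replace $U$ and the rays $\rho_i\setminus\bigcup F_j$ by their images. Choose the $j$-th collar to miss those of $\rho_1,\ldots,\rho_j$ that neither enter nor spiral onto $F_j$. Then each ray meets only finitely many collars. Spiralling rays become proper, and the lifts of all the rays keep their endpoints. So we may now assume that every $\rho_i$ is proper in $X$.

\smallskip
\textit{Step 3: Stretching $U$ over $X$.} Let $K_n$ be a compact exhaustion of $X$. We construct embeddings $e_n:U\to X$, homotopic to the inclusion $e_0$, and increasing path-connected sets $R_n$ whose interiors exhaust $U$, such that
\begin{itemize}
\item $e_n(R_n)$ is closed in $X$ and contains $K_n$,
\item $e_n$ is homotopic to $e_{n-1}$ relative to $R_{n-1}$, and
\item $\rho_n^\circ\subset R_n$, and the lifts of $e_n(\rho_n^\circ)$ have the required endpoints.
\end{itemize}
The later rays are carried along at each stage, and each of them is altered only on a compact part. Take $R_0$ compact, and containing an essential loop if $\Gamma\neq1$.

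At stage $n$, identify $U$ with $e_{n-1}(U)$, and suppose that $\rho_n$ has a non-empty tail $\tau$. This is a proper ray disjoint from $R_{n-1}$ and from the later rays. It has a closed half-strip neighborhood $W$, with core $\rho_n\cap W$, that misses $R_{n-1}$. By making $W$ thinner towards infinity, we can arrange that it meets each later ray in a compact set. There is a homeomorphism $W\setminus\tau\to W$ that fixes $\partial W$ and takes $\rho_n^\circ\cap W$ onto $\rho_n\cap W$. Extend it by the identity, and apply it to $U$. Now all of $\rho_n$ lies in $U$.

Add to $R_{n-1}$ the ray $\rho_n$ and a large compact path-connected subset of $U$. The result contains an essential loop or a proper ray, so Lemma \ref{engulf} applies to it. The inverse of the resulting isotopy makes the image of $U$ contain $K_n$. This defines $e_n$, and adding a further compact set gives $R_n$. If the list of rays is finite, the later stages involve only the compact sets.

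The limit $e:U\to X$ is a bijective local homeomorphism, hence a homeomorphism. It preserves orientation, and its equivariant lift takes each lifted $\rho_n^\circ$ to a ray with the required endpoint.

\smallskip
\textit{Step 4: Passing to $Y$.} Theorem \ref{moore} applies to the map $X\to Y$ induced by $\kappa\circ e^{-1}$. Let $f:Y\to X$ be the inverse of an approximating homeomorphism. The rays $\kappa(\rho_n^\circ)$ are proper in $Y$, and they have subrays that form a locally finite family. The full preimage of $\kappa(\rho_n^\circ)$ in $X$ is $e(\rho_n^\circ)$. Since the map is proper, we can choose the error function so small that $\tilde f$ takes each lifted subray into the $1$-neighborhood of the corresponding lift of $e(\rho_n^\circ)$. Together with Step 1, this gives all the chosen trajectories the required endpoints.

\smallskip
\textit{Step 5: The remaining leaves.} Any ordinary $s$ lies between chosen points $s^-$ and $s^+$, whose geodesics can be taken arbitrarily close to $P_s$ by (T3). The proper line $\tilde f(\LL_s)$ lies between the lines $\tilde f(\LL_{s^\pm})$. So each of its ends converges to a point of $A_s$. It crosses some chosen vertical trajectory exactly once, and the endpoints of that trajectory separate the two points of $A_s$. Hence the two limits are distinct. The argument for $t$ is the same.
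\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Necessity and uniqueness follow from Proposition \ref{unique}. If the pair binds, take $Y=\LL/\Gamma$ with the differential of \S4.1 and the homeomorphism of Proposition \ref{mark}. Declare the trajectories of ordinary leaves to be typical. By Lemma \ref{leaf} there is exactly one for each ordinary leaf, so (R1) follows from (T1). Condition (R2) holds by the definition of $\LL$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{Filling and binding}
Let $(\lambda,\lambda')\in\ML^h_g(\nn)\times\ML^v_g(\nn)$. We modify $X_0$, $\lambda$ and $\lambda'$ at the punctures, to obtain a hyperbolic surface $X$ with measured laminations $\mu$ and $\nu$. At a puncture $p$, write $w=w_p(\lambda)$ and $w'=w_p(\lambda')$. If $w=w'=0$, keep the cusp. Otherwise open it to a funnel with boundary geodesic $c_p$, and proceed as follows.
\begin{itemize}
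\item If $ww'\neq0$, let the arcs of $\lambda$ and of $\lambda'$ spiral onto $c_p$ in opposite senses. These are the senses in which the horizontal and vertical rays wind on a flat half-cylinder of period $w'+iw$.
\item If $w=0\neq w'$, extend the arcs of $\lambda'$ disjointly to the ideal boundary of the funnel, and add $c_p$ to $\lambda$ with infinite weight. The case $w'=0\neq w$ is symmetric.
\end{itemize}

\begin{lem}\label{isreal}
If $\Phi(q)=(\lambda,\lambda')$, then $q$ realizes $(\mu,\nu)$, for a suitable representative $f$ of its marking.
\end{lem}

\begin{proof}
A double pole has a flat half-cylinder as a neighborhood. Map it onto the funnel, taking closed geodesics to curves equidistant from $c_p$. If $ww'\neq0$, take the orthogonal rays to orthogonal rays. Otherwise, insert an isotopy of the circle that makes the rays in each strip converge to the chosen ideal point. Then (R1) holds by construction.

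Suppose that a typical horizontal ray and a typical vertical ray from one point converge to the same $\xi\in S^1$. The opposite rays have other endpoints, so $\xi$ is the only ideal point of the quadrant between the two rays. A horizontal ray that enters the quadrant through its vertical side cannot leave it. Hence the leaves of $\mu$ ending at $\xi$ have positive mass, and the same holds for $\nu$.

At most two leaves of a compact minimal lamination end at any ideal point. So $\xi$ is an endpoint of an atom of $\mu$ and of an atom of $\nu$. By our construction, this happens only if both atoms are the axis of one element $\gamma$. The quadrant is then crossed by a $\gamma$-invariant horizontal trajectory and a $\gamma$-invariant vertical trajectory that meet. They meet infinitely often, which is impossible. This proves (R2).
\end{proof}

\begin{lem}\label{fill}
The pair $(\lambda,\lambda')$ fills if and only if $(\mu,\nu)$ binds.
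\end{lem}

\begin{proof}
Suppose that $(\mu,\nu)$ binds. Then $\lambda$ and $\lambda'$ are not both empty. Let $\zeta\neq0$ be a compactly supported measured lamination on $X_0$ that crosses neither, and let $\eta$ be a lifted leaf of its geodesic representative on $X$. Since $\eta$ does not split the pair, one of its sides carries no mass. The closure of the endpoints of the leaves is invariant, so it contains the limit set. As the endpoints of $\eta$ are limit points, the side without mass covers a funnel. No leaf of $\zeta$ encircles a puncture, so this funnel belongs to a component of $\partial S$. But such a funnel contains leaves of infinite weight, a contradiction.

Conversely, suppose that $(\lambda,\lambda')$ fills, so that $\mu+\nu\neq0$. Every end of $X$ other than a cusp is cut off by a closed curve made of leaf segments, which we call its \textit{rim}. At a component of $\partial S$, the rim is formed by the infinite-weight arcs of the two laminations. If $c_p$ has infinite weight, it is the rim. If both laminations spiral onto $c_p$, the rim consists of a segment of each between consecutive crossings near $c_p$. No ordinary leaf lies entirely beyond a rim, and each leaf used in a rim is crossed by another leaf.

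If the pair does not bind, Lemma \ref{bind} gives a simple geodesic $\eta$ whose lifts split it. This geodesic misses the rims. It cannot lie beyond a rim, for then one side of a lift would contain no ordinary leaf.

Suppose that some ray of $\eta$ does not exit a cusp. Being simple, it stays in a compact set, and so it accumulates on the support of a measured lamination $\zeta$ that crosses no leaf. Each $c_p$ is either crossed by a leaf or lies beyond a rim, so it is not a leaf of $\zeta$. Thus $\zeta$ defines a compactly supported lamination on $X_0$, contrary to filling.

Hence both ends of $\eta$ exit cusps. The boundary curves of a thin neighborhood of $\eta$ and these cusps miss both laminations. By filling, each of them bounds a disk or encircles a puncture. Then $S$ is a sphere with at most three punctures and no boundary, and no arc ends at any puncture. So $\lambda$ and $\lambda'$ are both empty, a contradiction.
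\end{proof}

\subsection{The singular-flat geometry at the ends}

\begin{prop}\label{onto}
Every filling pair is in the image of $\Phi$.
\end{prop}

\begin{proof}
By Lemma \ref{fill} and Theorem \ref{thm1}, the pair $(\mu,\nu)$ is realized by a differential $q$ on $Y=\LL/\Gamma$, with a homeomorphism $f:Y\to X$. Fix a lifted end of $X$, and let $\gamma$ generate its stabilizer. (If $S$ is a disk, $\gamma=1$.) In each case we exhibit a closed $\gamma$-invariant set $E\subset\LL$ such that $E/\cyc$ is conformally a punctured disk.

\smallskip
\textit{A boundary component, with $n_i>2$.} The infinite-weight leaves at this end form a chain in which each crosses the next, and they give infinite rays in the two trees. Let $s$ be interior to one of these rays in $T_\mu$. By Lemma \ref{leaf}, $\LL_s$ is the entire line of $T_\nu$ that joins the two neighboring rays. So $\LL$ contains a Euclidean half-plane for each leaf of the chain, and consecutive half-planes overlap in a quadrant.

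Let $E$ be the union of slightly smaller closed half-planes. Then $E/\cyc$ is a complete flat half-open annulus without zeros. It is exhausted by parallel polygons whose lengths grow linearly, so it has infinite modulus. Completeness and the absence of zeros imply that $q$ has a pole at the puncture; this is \cite[Lemma 9.6]{Oss}, applied to $\sqrt q$ on a double cover. There are $n_i-2$ horizontal half-planes, so the order of the pole is $n_i$.

\smallskip
\textit{A puncture with exactly one of $w,w'$ zero.} Say $w=0$. The axis of $\gamma$ gives a ray in $T_\mu$ fixed by $\gamma$. The leaves crossing it give a line in $T_\nu$, which $\gamma$ translates by $|w'|$. Let $E$ be the product of a closed subray with this line. Its quotient is a half-cylinder of period $\pm w'$.

\smallskip
\textit{A puncture with $ww'\neq0$.} Use the upper half-plane, with $\gamma$ a dilation. Up to symmetry, the spiralling leaves of $\mu$ join $\infty$ to points $u>0$, and those of $\nu$ join $0$ to points $u'>0$. They cross when $u<u'$. These leaves and the gaps between them form lines in the two trees. Parametrize the lines by $s,t\in\R$, increasing with $u,u'$, so that $\gamma^{\pm1}$ adds $(|w|,|w'|)$. By equivariance, $A_s$ and $B_t$ are disjoint and linked on
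\[
E=\{(s,t)\mid t/|w'|-s/|w|\geq C\}
\]
for large $C$. The quotient is a half-cylinder. The real and imaginary parts of its period have absolute values $|w'|$ and $|w|$, and our choice of the senses of spiralling makes the period $\pm(w'+iw)$.

\smallskip
\textit{A cusp.} Let $\xi$ be the fixed point of $\gamma$. A small horoball at $\xi$ meets no leaf, so it lies in $\gamma$-invariant gaps $P_s$ and $P_t$. We claim that $A_s\cap B_t=\{\xi\}$. Otherwise, the geodesic from $\xi$ to another common point crosses no leaf. It has $\cyc$-translates of any given leaf on both sides, so it splits the pair.

Thus $A_s$ and $B_t$ alternate periodically along the line $S^1\setminus\{\xi\}$. The proof of Lemma \ref{star} applies on this line, with indices in $\mathbb Z$ and equivariant choices. It gives a bi-infinite chain of rectangles around $(s,t)$, contained in $\LL$ except for their common vertex. Take $E$ to be a smaller closed chain, with the vertex removed. Its quotient is a punctured cone with angle a positive multiple of $\pi$. So $q$ has at most a simple pole there.

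\smallskip
If $\Gamma=\cyc$, these punctured disks are ends of $Y$. Otherwise $\LL$ is conformally a disk, on which $\gamma$ acts as a primitive parabolic element of $\Gamma$, and so a smaller punctured disk embeds as an end of $Y$. Since $Y$ is homeomorphic to $X$, we have found all its ends. Hence $q$ is meromorphic on a closed surface, with poles of the required orders.

At each component of $\partial S$, the half-planes above match the lifted asymptotic directions with the lifted marked points, equivariantly and in order. Modify $f$ near $\partial S$ to a marking that induces this matching, and put $a_p=w'+iw$ at each puncture. By (R1) and \eqref{res}, the resulting point of $Q^\pm_g(\nn)$ is mapped to $(\lambda,\lambda')$.
\end{proof}

\subsection{Continuity}

\begin{lem}\label{cont}
The map $\Phi$ is continuous.
\end{lem}

\begin{proof}
Let $q_j\to q$. Choose representatives of the markings so that the differentials converge locally uniformly on the interior of $S$. For $y,y'$ in the universal cover, let $d_q(y,y')$ be the infimum of $\int|\mathrm{Im}\sqrt q|$ over the paths joining them. We claim that $d_{q_j}(y,y')\to d_q(y,y')$. Testing on a fixed path gives $\limsup d_{q_j}\leq d_q$.

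For the other inequality, recall that a geodesic in the metric completion of the universal cover crosses each regular trajectory at most once, and minimizes the transverse measure. So there are paths $c_j$ from $y$ to $y'$ that minimize both the $q_j$-length and the transverse measure, up to an error $1/j$. Their lengths are bounded. Hence their projections avoid a fixed neighborhood of the poles of $q$ of order at least two.

Let $B$ be the $\delta$-neighborhood, in the $q$-metric, of the zeros of $q$ and of the punctures with $a_p=0$. Modify $c_j$ so that it visits each lifted component of $B$ at most once, along a path of $q$-length at most $3\delta$. The components are a definite distance apart, so for large $j$ the number of visits is at most a constant $C$ independent of small $\delta$. On the rest of the path, the two transverse measures differ by $o(1)$ times the length. Therefore
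\[
d_q(y,y')\leq\liminf d_{q_j}(y,y')+3C\delta .
\]
Letting $\delta\to0$ proves the claim.

The metric quotient of $d_q$ is the horizontal tree of $q$. The intersection numbers of $\mathcal H(q)$ are given by \eqref{len} with $d=d_q$. The masses in its spectrum are given by \eqref{cr}, with each $y_i$ in the corresponding horizontal half-plane. If $y_i$ is chosen close to the pole, along the vertical asymptotic direction, it also lies in that half-plane for all nearby differentials. Finally, $w_p(\mathcal H(q))=\mathrm{Im}\,a_p$. Thus $\sigma(\mathcal H(q_j))\to\sigma(\mathcal H(q))$, and Lemma \ref{spec} gives $\mathcal H(q_j)\to\mathcal H(q)$. The same argument applies to $\mathcal V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{isreal}, Theorem \ref{thm1} and Lemma \ref{fill}, every pair in the image of $\Phi$ fills. Proposition \ref{onto} is the converse.

If $\Phi(q)=\Phi(q')$, then both differentials realize the same pair $(\mu,\nu)$, so they are isomorphic by Theorem \ref{thm1}. The isomorphism is equivariant and preserves the endpoints of the trajectories in each lifted half-plane. It therefore respects the markings. By \eqref{res} it also respects the numbers $a_p$. So $\Phi$ is injective.

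By Lemma \ref{cont} and Theorem \ref{shear}, $\Phi$ is now a continuous injection between manifolds of dimension $2\chi$. Invariance of domain shows that it is an open embedding.
\end{proof}

\end{document}
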